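\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Few ratios of sums]{Sets with few ratios of sums have bounded doubling: the conjecture of Roche-Newton and Zhelezov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite set $A\subset\mathbb C$ with $|(A+A)/(A+A)|\le K|A|^2$, where $K\ge2$, satisfies $|A+A|\le K^C|A|$ for an absolute constant $C$. This confirms a conjecture of Roche-Newton and Zhelezov, with polynomial bounds. The same holds for differences, which characterises the grids $A\times A$ for which Ungar's theorem on directions is tight up to a constant. The main tool is a lower bound for additive energy, obtained from the product formula and a sieve.
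\end{abstract}

\maketitle

\section{Introduction}

Very few sum-product inequalities are known with the correct order of magnitude. One of them follows from Ungar's theorem \cite{U} on the directions determined by a planar point set: if $A\subset\mathbb R$ is finite\footnote{All sets of numbers in this paper are finite, and quotients with denominator zero are omitted. We write $X\ll Y$ or $Y\gg X$ if $X\le CY$ for an absolute constant $C$.} and $|A|\ge2$, then
\begin{equation}\label{ungar}
\left|\frac{A-A}{A-A}\right|\ge |A|^2-2 .
\end{equation}
Another is the bound
\begin{equation}\label{balog}
\left|\frac{A+A}{A+A}\right|\gg |A|^2
\end{equation}
of Balog and Roche-Newton \cite{BRN}, which holds for $A\subset \mathbb C$. Every set with $|A+A|\ll|A|$ attains both bounds up to a constant. Roche-Newton and Zhelezov \cite{RNZ} conjectured that no other set does.

\begin{conjecture}\label{conj}
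For every $c$ there is $c'$ such that, for all $A\subset\mathbb C$,
$$\left|\frac{A+A}{A+A}\right|\le c|A|^2\ \Longrightarrow\ |A+A|\le c'|A|.$$
\end{conjecture}

They raised the same question for $\frac{A-A}{A-A}$, $(A-A)(A-A)$ and $A(A+A+A+A)$. Under the hypothesis of the conjecture they obtained $|A+A|\ll|A|^2\exp(-C\log^{1/3-\epsilon}|A|)$. For real sets with $\left|\frac{A-A}{A-A}\right|\ll|A|^2$, Shkredov \cite{Sh} proved that $|A-A|\ll|A|^{5/3}\log^{5/6}|A|$. Related estimates can be found in \cite{L,MPRRS,RN}. Sets in number fields of large degree have recently disproved the sum-product conjecture over $\mathbb R$ \cite{BSSZ}, so one might have expected a counterexample here too. We show that the conjecture is true, with $c'$ polynomial in $c$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $A\subset\mathbb C$ and $K\ge2$,
\begin{enumerate}
\item if $\left|\frac{A+A}{A+A}\right|\le K|A|^2$, then $|A+A|\le K^C|A|$;
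\item if $\left|\frac{A-A}{A-A}\right|\le K|A|^2$, then $|A-A|\le K^C|A|$.
\end{enumerate}
\end{theorem}

By Freiman's theorem, the sets for which \eqref{ungar} or \eqref{balog} is tight up to a constant are therefore exactly the dense subsets of generalised arithmetic progressions of bounded rank. Since $K$ is unrestricted, the theorem also strengthens \eqref{balog} to
$$\left|\frac{A+A}{A+A}\right|\gg|A|^2\left(\frac{|A+A|}{|A|}\right)^{1/C}.$$
Geometric progressions show that $C\ge1$. Our value of $C$ is large, and we do not determine the best one.

For $(A-A)(A-A)$ and $A(A+A+A+A)$ the analogue of Conjecture \ref{conj} is false, by a simple example given at the end of the paper. So a proof has to distinguish ratios from products, which an upper bound for multiplicative energy cannot do. We work with the \emph{additive energy} $E^+(A,B)$, the number of solutions to $a-b=a'-b'$ with $a,a'\in A$ and $b,b'\in B$. The main tool is the following.

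\begin{theorem}\label{energy}
For every $\Lambda\ge1$ there is $C(\Lambda)$ with the following property. Let $K,M\ge2$, and let $A,B\subset\mathbb C$ satisfy $|A|=|B|=N$ and
$$\left|\frac{A-B}{A-B}\right|\le KN^2,\qquad E^+(A,B)\le \frac{N^3}{M},\qquad |A-B|\le M^\Lambda N.$$
Then $M\le K^{C(\Lambda)}$.
\end{theorem}

To see the idea, think of integers, and write $t=(a-b)/(c-d)$. If $M$ is much larger than $K$, then many values of $a$ remain possible once $b$ and $t$ are known. All of them are congruent to $b$ modulo the numerator of $t$. If there is little cancellation in $t$, these congruences exhaust what the product formula allows. The possible values of $a$ must then be equidistributed at every place where $A$ is visibly spread out. This cannot happen, because the size of $t$ says something about the size of $a-b$.

The use of the product formula, over all places and scales, to force equidistribution comes from OpenAI's work on pinned distances \cite{O}. The difficulty here is the cancellation. Common factors of $a-b$ and $c-d$ may occur at unboundedly many scales, and we cannot afford any loss that grows with $N$. We control them by two arguments modelled on Gallagher's larger sieve \cite{G}.

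Theorem \ref{energy} is proved in section 2. In section 3 we deduce Theorem \ref{main}, in a form for two sets, and give the example for products.

\section{Additive energy of sets with few ratios}

Throughout this section we assume the hypotheses of Theorem \ref{energy}, and suppose for a contradiction that $M>K^{C(\Lambda)}$ with $C(\Lambda)$ large. In particular $M$ is large, and $N\ge M$ because $E^+(A,B)\ge N^2$. Put
\begin{gather*}
\delta=M^{-1/4},\qquad \theta_0=M^{-1/20},\qquad p_0=M^{-1/200},\\
L=M^{1/500},\qquad \tau=M^{-1/1000},\qquad \eta=c_1/K,
\end{gather*}
where $c_1>0$ is a sufficiently small absolute constant. The Pl\"unnecke--Ruzsa inequalities (see \cite{TV}) give
\begin{equation}\label{plun}
|3A-2B|\le M^{O_\Lambda(1)}N,
\end{equation}
where $jA$ denotes the $j$-fold sum set.

\subsection{Quadruples, moves and scales}

We need the Szemer\'edi--Trotter Theorem \cite{ST}, in the complex form due to T\'oth \cite{T} and Zahl \cite{Z}.

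\begin{theorem}[The Szemer\'edi--Trotter Theorem]\label{st}
For $P\subset\mathbb C^2$ and $j\ge2$, the number of lines containing at least $j$ points of $P$ is $O(|P|^2/j^3+|P|/j)$.
\end{theorem}

If $P$ is a Cartesian product, a line not parallel to an axis contains at most $|P|^{1/2}$ of its points. For such lines the second term can be dropped.

\medskip
\textbf{Step 1.} By the Nullstellensatz we can specialise $A$ and $B$ to algebraic numbers, keeping distinct elements of $A$, of $B$ and of $(A-B)\cup\{0\}$ distinct. The hypotheses and \eqref{plun} are preserved, so we may assume that $A$ and $B$ lie in a number field $F$. We then replace them by disjoint subsets of size $\lfloor N/2\rfloor$, without changing $N$.

For a \emph{quadruple} $q=(a,b,c,d)\in A\times B\times A\times B$ write
$$x=a-b,\qquad y=c-d,\qquad t=x/y.$$
Its \emph{mirror image} is $(c,d,a,b)$. Call $q$ \emph{$j$-poor} if the line through $(c,a)$ and $(d,b)$, which has slope $t$, contains at most $j$ points of each of $A\times A$ and $B\times B$. By Theorem \ref{st} and dyadic summation, all but $O(N^4/j)$ quadruples are $j$-poor. Since $a$, $c$ and $t$ determine the line, and so do $b$, $d$ and $t$,
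\begin{equation}\label{codeg}
\text{at most $jN$ $j$-poor quadruples have a given $(a,t)$ or a given $(b,t)$.}
\end{equation}

Take the $j$-poor quadruples for a large absolute constant $j$. There are at least $N^4/20$ of them. Let $c_0=1/200$. Whenever a value of $a$, of $b$, of $(a,b)$ or of $t$ is taken by fewer than $c_0N^3$, $c_0N^3$, $c_0N^2$ or $c_0N^2/K$ remaining quadruples respectively, delete these quadruples and their mirror images. At most $8c_0N^4$ are deleted, so a nonempty set $\cH$ remains. Discard the elements of $A$ and $B$ that do not occur in $\cH$. Both sets still have at least $c_0N$ elements.

From now on $q$ is uniformly random in $A\times B\times A\times B$. For every $a\in A$ and every set $\cT$ of ratios, the construction and \eqref{codeg} give
\begin{equation}\label{H}
\PP(\cH\mid a)\ge c_0,\qquad \PP(\cH,\ t\in\cT\mid a)\ll K\,\PP(t\in \cT).
\end{equation}
The same holds for every $b\in B$.

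\medskip
\textbf{Step 2.} Let $\cH_1\supset\cH$ consist of the $L$-poor quadruples whose ratio is shared by at least $N^2/L$ $L$-poor quadruples. Its complement has probability $O(K/L)$. Define
$$G=\{(a,b):\PP(\cH_1\mid a,b)\ge c_0\}.$$
Then $\PP((a,b)\notin G)\ll K/L$ and $\cH\subset G\times G$.

Call $q$ \emph{diffuse} if
$$\PP(a,b\mid t)\le\delta/N\quad\text{and}\quad\PP(c,d\mid t)\le\delta/N,$$
where the probabilities are evaluated at the values taken by $q$. Let $r(x)$ be the number of pairs in $A\times B$ with difference $x$, and $n(t)$ the number of quadruples with ratio $t$. Then $\PP(a,b\mid t)=r(y)/n(t)$. The energy hypothesis gives $\PP(r(y)>\delta^2N)\ll\delta^2$, and the bound on the number of ratios gives $\PP(n(t)<\delta N^2)\ll K\delta$. So $q$ is diffuse with probability $1-O(K\delta)$.

A \emph{move} is a pair $(q,q')$ of quadruples with the same ratio. In a random move, $q$ and $q'$ are uniform and are conditionally independent given $t$. We write
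$$\lambda=x'/x=y'/y.$$
A move is \emph{regular} if $q$ and $q'$ are diffuse and $q\in G\times G$. Mirroring both quadruples preserves probability, regularity and $\lambda$.

\medskip
\textbf{Step 3.} For each place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. All sums $\sum_v$ carry the weights $[F_v:\mathbb Q_v]/[F:\mathbb Q]$, so the product formula reads $\sum_v\log|z|_v=0$ for $z\ne0$. Put $\iota_v=1$ at archimedean places and $\iota_v=0$ at finite ones, so that $\sum_v\iota_v=1$. The height $h(z)=\sum_v\log^+|z|_v$ satisfies
$$h(1/z)=h(z),\qquad h(zz')\le h(z)+h(z'),\qquad h(z\pm z')\le h(z)+h(z')+1.$$

Let $\Delta_v$ be the diameter of $A\cup B$ at $v$. For a difference $z$ of two distinct elements of $A\cup B$, let $D_v(z)=\log(\Delta_v/|z|_v)\ge0$. By the product formula,
\begin{equation}\label{pf}
\textstyle\sum_vD_v(z)\ \text{ does not depend on $z$.}
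\end{equation}
Since $D_v(x')\ge0$ and $D_v(y')\ge0$, every move satisfies
\begin{equation}\label{gcd}
\log^+|\lambda|_v\le\min\{D_v(x),D_v(y)\}.
\end{equation}
Informally, the denominator of $\lambda$ is a common factor of $x$ and $y$. This inequality has no analogue for products.

A \emph{scale} is a pair $\sigma=(v,s)$ with $s\ge0$. Its radius is $\rho_\sigma=e^{-s}\Delta_v$, and we integrate over scales using $d\sigma=\sum_v ds$. A pair $(a,b)$ is \emph{$\sigma$-close} if $|a-b|_v<\rho_\sigma$, that is, if $D_v(x)>s$. Define
$$Q(\sigma)=\PP\big((a,b)\in G\text{ and $(a,b)$ is $\sigma$-close}\big).$$
This function is nonincreasing and right continuous in $s$, and its support has finite measure. Let $S_v$ be the least $s\ge 0$ with $Q(v,s)\le\theta_0$.

The \emph{cells} at scale $\sigma$ are the open discs of radius $\rho_\sigma$ if $v$ is finite, and the squares of a grid of side $\rho_\sigma/2$ in $\mathbb C$ if $v$ is archimedean. Points of one cell are at distance less than $\rho_\sigma$, and only $O(1)$ cells contain a point at distance less than $\rho_\sigma$ from a given cell.

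\subsection{Rare common factors}

The heart of the proof is the next lemma. It says that factors which rarely divide $x$ contribute little to the denominator of a typical $\lambda$. Call a regular move \emph{tame} if
\begin{equation}\label{tame}
\sum_v(\log|\lambda|_v-S_v-\iota_v)^+<p_0\,(h(\lambda)+1).
\end{equation}

\begin{lemma}\label{key}
The regular moves that are not tame have probability at most $p_0$.
\end{lemma}

We begin with a version of the larger sieve.

\begin{lemma}\label{sieve}
Let $m$ be the restriction of $\PP$ to some set of moves, and let $z$ denote either $x'$ or $q'$. Suppose that under $m$ the conditional laws of $a$ given $(z,b)$, and of $b$ given $(z,a)$, have no atom larger than $\kappa$. Let $A_1\subset A$ and $B_1\subset B$ consist of values of $a$ and of $b$ with $m$-mass at least $p/N$, and put
$$w(\sigma)=\PP\big((a,b)\in A_1\times B_1\text{ and $(a,b)$ is $\sigma$-close}\big).$$
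Let $e(\sigma)$ be the $m$-mass of the moves for which $(a,b)$ is $\sigma$-close. Then, for every set $\Xi$ of scales of finite measure,
$$p^2\int_\Xi w\,d\sigma\ll\int(h(\lambda)+1)\,dm+\int_\Xi(e^2+\kappa)\,d\sigma.$$
\end{lemma}

\begin{proof}
Fix $\sigma$. For a cell $I$ put $\alpha_I=|A_1\cap I|/N$ and $\beta_I=|B_1\cap I|/N$, so that $w(\sigma)\ll\sum\alpha_I^2+\sum\beta_I^2$. Let $f_I$ be the mass of the moves with $a\in I$ for which $(a,b)$ is not $\sigma$-close. The numbers $(p\alpha_I-f_I)^+$ have sum at most $e(\sigma)$, and hence
$$p^2\sum\alpha_I^2\le2\sum f_I^2+2e(\sigma)^2.$$

Let $m_2$ be the measure on pairs of moves which has both marginals equal to $m$, and under which the two moves share $(z,b)$ and are conditionally independent given this value. Since $m$ has total mass at most $1$, the Cauchy--Schwarz inequality shows that $\sum f_I^2$ is at most the $m_2$-mass of the event that $a_1,a_2$ lie in one cell and neither is $\sigma$-close to $b$. The event $a_1=a_2$ has mass at most $\kappa$. Therefore
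$$\sum f_I^2\le\kappa+m_2\big(0<|a_1-a_2|_v<\rho_\sigma\le|a_1-b|_v\big).$$
For fixed $a_1\ne a_2$ and $b$, the scales at which the last event occurs have measure at most $h\big((a_1-b)/(a_1-a_2)\big)$. The two moves share $x'$, so $(a_1-a_2)/(a_1-b)=1-\lambda_1/\lambda_2$. The height is thus at most $h(\lambda_1)+h(\lambda_2)+1$. Integrate over $\Xi$, and argue in the same way for $\sum\beta_I^2$.
\end{proof}

For $\theta\le\theta_0$, a \emph{$\theta$-system} is a family $\cE=(E_\sigma)$, piecewise constant in $s$, such that $E_\sigma$ is a set of $\sigma$-close pairs in $G$, $\PP(E_\sigma)\le\theta$, and $E_\sigma$ is empty unless $Q(\sigma)\le\theta_0$. Its \emph{support} is the set of scales with $E_\sigma\neq\emptyset$. For a move, let $h_\cE$ be the measure of the set
$$\{\sigma=(v,s):\ \log|\lambda|_v>s+\iota_v,\ (a,b)\in E_\sigma,\ (c,d)\in E_\sigma\}.$$
A regular move is a \emph{$p$-witness} if $h_\cE\ge p(h(\lambda)+1)$. The system is \emph{$p$-heavy} if the $p$-witnesses have probability at least $p$.

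For fixed $\mu\in F$, the scales with $\log|\mu|_v>s$ have measure $h(\mu)$. If $h(\mu)>0$, Markov's inequality gives
\begin{equation}\label{markov}
\PP_{(c,d)}\Big(\int 1\big[\log|\mu|_v>s,\ (c,d)\in E_\sigma\big]\,d\sigma\ge p\,h(\mu)\Big)\le\frac\theta p .
\end{equation}

We show that a heavy system can be made sparser, and then that it cannot be very sparse.

\begin{lemma}\label{thin}
Let $p\ge M^{-1/100}$, and let $\cE$ be a $p$-heavy $\theta$-system. Then there is a $(p/2)$-heavy $\theta\sqrt\delta$-system whose support lies in that of $\cE$.
\end{lemma}

\begin{proof}
Start with the set of $p$-witnesses, which is closed under mirroring, and with $E'_\sigma=\emptyset$ for all $\sigma$. At each stage let $A_1$ and $B_1$ be the sets of values of $a$ and $b$ in the remaining moves. Apply the following operations for as long as one of them has an effect.
\begin{enumerate}
\item If a value of $a$ or of $b$ has remaining mass less than $p/(16N)$, or a value of $(x',a)$ or of $(x',b)$ has remaining mass less than $p\,\PP(x')/(16N)$, discard the corresponding moves and their mirror images.
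\item Freeze every unfrozen scale for which $E_\sigma\cap(A_1\times B_1)$ has probability at most $\theta\sqrt\delta$, and let $E'_\sigma$ be this set from then on.
\item Set aside every remaining move with $h_{\cE'}\ge h_\cE/2$.
\end{enumerate}
The remaining set stays closed under mirroring, so its moves also have $(c,d)\in A_1\times B_1$. The first operation discards total mass at most $p/2$. If no move remains at the end, the moves set aside show that $\cE'$ is $(p/2)$-heavy.

Suppose that some moves remain. Let $m$ be the restriction of $\PP$ to them and $\Xi$ the set of unfrozen scales, and use the notation of Lemma \ref{sieve}. For a remaining move, the frozen scales contribute exactly $h_{\cE'}$ to $h_\cE$. So $\Xi$ contributes at least $p(h(\lambda)+1)/2$, and in particular has positive measure. As $(a,b)$ and $(c,d)$ are independent under $\PP$,
$$\int(h(\lambda)+1)\,dm\le\frac{2\theta}{p}\int_\Xi w\,d\sigma.$$
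On $\Xi$ we have $w>\theta\sqrt\delta$ and $e\le\min\{w,\theta_0\}$.

It remains to bound $\kappa$ for $z=x'$. Fix $a$, $b$ and $x'$, and with them $\lambda$. By \eqref{markov}, the pairs $(c,d)$ that can occur in a witness have probability at most $\theta/p$. Given $t$, the probability that $q'$ is diffuse and has the prescribed $x'$ is at most $r(x')\delta/N$. Hence
$$m(a,b,x')\le\frac{\theta\delta}{pN}\,\PP(x').$$
As the first operation no longer applies, we can take $\kappa\ll\theta\delta/p^2$. Lemma \ref{sieve} now gives
$$p^2\ll\theta_0/p+\sqrt\delta/p^2,$$
which is false for $p\ge M^{-1/100}$.
\end{proof}

\begin{lemma}\label{deep}
Let $\cE$ be a $p$-heavy $\theta$-system such that $\theta/2\le Q(\sigma)\le p/100$ on its support. Then $\theta\ge(p/M)^{O_\Lambda(1)}$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the support and $\ell>0$ its measure. Since $\EE h_\cE\le\theta^2\ell$, the $p$-witnesses with
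$$h(\lambda)+1\le H:=2\theta^2\ell/p^2$$
have probability at least $p/2$. The pairs in $G$ that are $\sigma$-close on more than half of $\Xi$ have probability at most $p/50$. We can therefore fix a pair $(a,b)$, which is $\sigma$-close on at most half of $\Xi$, given which these witnesses have probability at least $p/4$.

Choose two such witnesses independently, according to their conditional law. The law of each $(c_i,d_i)$ is at most $4/p$ times the uniform law. By \eqref{markov}, each $\lambda_i$ has no atom larger than $4\theta/p^2$. By \eqref{gcd}, for every $\sigma\in\Xi$ the probability that $\log|\lambda_2|_v>s$ is at most $4Q(\sigma)/p\le1/25$. So the following event has probability at least $1/2-2/25>1/4$:
\begin{quote}
$h(\lambda_1)\ge h(\lambda_2)$, and $\log|\lambda_2|_v\le s$ on at least half of the scales counted by $h_\cE$ for the first move.
\end{quote}
Condition on this event and put $\mu=\lambda_1+\lambda_2$. At the scales just mentioned, $\log|\mu|_v>s$ and $(c_1,d_1)\in E_\sigma$. Their measure is at least $p(h(\lambda_1)+1)/2\ge p\,h(\mu)/4$. By \eqref{markov}, a given value of $\mu$ therefore confines $(c_1,d_1)$ to an event of probability $O(\theta/p^2)$. Together with the first move, it also determines $\lambda_2$. It follows that every atom of $\mu$ is $O(\theta^2/p^4)$.

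Note that $\mu x\in2A-2B$. For $\sigma\in\Xi$, the bound $Q(\sigma)\ge\theta/2$ provides $\gg\theta N$ elements of $A$ that are all $\sigma$-close to one point. Translates of this set by sufficiently separated elements of $2A-2B$ are disjoint. By \eqref{plun}, the set $2A-2B$ therefore meets at most $M^{O_\Lambda(1)}/\theta$ cells.

Let $\tilde\mu$ be an independent copy of $\mu$. Then $\mu x$ and $\tilde\mu x$ lie in one cell with probability at least $\theta M^{-O_\Lambda(1)}$. We may assume that this is at least twice the probability that $\mu=\tilde\mu$, since otherwise the lemma follows from the bound on atoms. Thus
$$\PP\big(0<|\mu x-\tilde\mu x|_v<\rho_\sigma\big)\ge\theta M^{-O_\Lambda(1)}\qquad(\sigma\in\Xi).$$
Integrating over the scales in $\Xi$ with $\rho_\sigma\le|x|_v$ gives
$$\ell\,\theta M^{-O_\Lambda(1)}\le\EE\, h(\mu-\tilde\mu)\ll H=2\theta^2\ell/p^2,$$
as required.
\end{proof}

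\begin{proof}[Proof of Lemma \ref{key}]
Let $E_\sigma$ consist of all $\sigma$-close pairs in $G$ if $Q(\sigma)\le\theta_0$, and let it be empty otherwise. By \eqref{gcd}, for a regular move $h_\cE$ is the left side of \eqref{tame}. Let $j_0=\lceil C_1\log_2M\rceil$, where $C_1$ is large in terms of $\Lambda$. For $j\ge j_0$, let $\cE_j$ be the restriction of $\cE$ to the scales with $2^{-j-1}<Q\le2^{-j}$. Let $\cE_*$ be its restriction to those with $Q>2^{-j_0}$.

By Lemma \ref{deep}, no $\cE_j$ is $(p_0/j^2)$-heavy. If $\cE_*$ were $(p_0/2)$-heavy, then $O(C_1)$ applications of Lemma \ref{thin} would give a $p$-heavy $2^{-j_0}$-system with $p\ge M^{-1/100}$ and with $2^{-j_0}<Q\le\theta_0$ on its support. This also contradicts Lemma \ref{deep}. Since $h_\cE=h_{\cE_*}+\sum_j h_{\cE_j}$ and $\sum_{j\ge j_0}j^{-2}<1/2$, the lemma follows from the union bound.
\end{proof}

\subsection{Proof of Theorem \ref{energy}}

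Let $u_v$ be the least $u\ge0$ with $\PP(D_v(x)>u)\le\eta$, and put
$$U=1+\sum_vu_v,\qquad T=\sum_v\int_0^{S_v}Q(v,s)\,ds.$$
We will bound one quantity from above and from below by multiples of $U$. First we show that $U$ controls everything else.

\begin{lemma}\label{TU}
We have $T\ll U$ and $\EE\big[(h(\lambda)+1)1_{\mathrm{tame}}\big]\ll U$.
\end{lemma}

\begin{proof}
By \eqref{gcd} and \eqref{tame}, a tame move satisfies
$$h(\lambda)+1\ll1+\sum_v\min\{D_v(x),D_v(y),S_v\}.$$
Since $x$ and $y$ are independent, and $Q(v,s)\le\eta$ for $s\ge u_v$,
\begin{equation}\label{cost}
\EE\big[(h(\lambda)+1)1_{\mathrm{tame}}\big]\ll1+\sum_v\int_0^{S_v}Q^2\,ds\le U+\eta T.
\end{equation}
It is therefore enough to bound $T$.

Starting from the tame moves, repeatedly delete those with a given value of $(q',a)$ or $(q',b)$ if their remaining mass is less than $\sqrt\delta\,\PP(q')/N$. This removes mass at most $2\sqrt\delta$. Let $m$ be the restriction of $\PP$ to the moves left. As $q$ is diffuse, Lemma \ref{sieve} applies with $z=q'$ and $\kappa=\sqrt\delta$.

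By Lemma \ref{key}, the moves with $q\in\cH$ that are missing from $m$ have probability $O(p_0)$. Let $V$ be the set of values of $a$ and of $b$ with $m$-mass less than $c_0/(2N)$. The first part of \eqref{H} gives $|V|\ll p_0N$. Take $A_1=A\setminus V$ and $B_1=B\setminus V$. Every ratio that occurs in $\cH_1$ does so at least $N^2/L$ times. By \eqref{codeg}, only $O(p_0LN^2)$ of these occurrences have $a$ or $b$ in $V$, and this is less than half of them. Using the definition of $G$, for $s\ge u_v$ we obtain
\begin{align*}
Q(v,s)&\ll\PP\big(\cH_1,\ D_v(x)>s,\ D_v(y)\le u_v\big)\\
&\le2\,\PP\big(a,b\notin V,\ |t|_v<e^{u_v-s}\big)\le 2w(v,s-u_v).
\end{align*}
Hence $T\ll U+\int_\Xi w\,d\sigma$, where $\Xi=\{(v,s):u_v\le s<S_v-u_v\}$. On $\Xi$ we have $\theta_0<Q\le\eta$ and $e\le Q$. Lemma \ref{sieve} and \eqref{cost} now give
$$T\ll U+\eta T+(\sqrt\delta/\theta_0)T.$$
The last two terms can be absorbed when $c_1$ is small.
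\end{proof}

Next we measure how far $a$ is from being equidistributed once $b$ and $t$ are known. Let $\phi_v(r)=1[r>0]$ at finite places and $\phi_v(r)=\exp(-e^{-2r})$ at archimedean ones. For $s\in\mathbb R$ put
$$k_{v,s}(z)=\phi_v(D_v(z)-s),\qquad k_{v,s}(0)=1.$$
The kernel $k_{v,s}(a-a')$ is either the indicator of an equivalence relation or a Gaussian. It is therefore positive semidefinite, and equals $\langle\xi(a),\xi(a')\rangle$ for some unit vectors $\xi(\cdot)=\xi_{v,s}(\cdot)$ indexed by $A\cup B$.

Let $a^*$ be a conditionally independent copy of $a$ given $(b,t)$, and $b^*$ a conditionally independent copy of $b$ given $(a,t)$. Define
$$\Gamma_v(s)=\EE\big[k_{v,s}(a-a^*)+k_{v,s}(b-b^*)-2k_{v,s}(a-b)\big].$$
Since $a$ and $b$ are independent,
\begin{equation}\label{gamma}
\begin{split}
\Gamma_v(s)={}&\EE\big\|\EE(\xi(a)\mid b,t)-\EE\xi(a)\big\|^2+\EE\big\|\EE(\xi(b)\mid a,t)-\EE\xi(b)\big\|^2\\
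&+\big\|\EE\xi(a)-\EE\xi(b)\big\|^2 .
\end{split}
\end{equation}
In particular $\Gamma_v\ge0$.

\begin{lemma}\label{gain}
There is an absolute constant $s_0$ such that, for every place $v$,
$$\int_0^{u_v+s_0\iota_v}\Gamma_v(s)\,ds\gg\eta^4(u_v+\iota_v).$$
\end{lemma}

\begin{proof}
We drop the subscript $v$. Suppose first that $v$ is archimedean and $u\le100$. For $s\ge0$ the set $A$ meets $O(e^{2s})$ cells, so $\|\EE\xi(a)\|^2\gg e^{-2s}$. On the other hand,
$$\langle\EE\xi(a),\EE\xi(b)\rangle=\EE k_s(x)\le\eta+\exp(-e^{2(s-100)}).$$
If $s_0$ is large and $c_1$ is then chosen small, the last term of \eqref{gamma} is $\gg1$ for $s\in[s_0-1,s_0]$. This settles the first case. There is nothing to prove if $v$ is finite and $u=0$, so from now on $u>100\iota$.

We claim that
\begin{equation}\label{spread}
\PP(D(x)\le0.9u)\ge\eta.
\end{equation}
Suppose not. By averaging, there is a disc of radius $2^\iota e^{-0.9u}\Delta$ which contains all but a proportion $2\eta$ of each of $A$ and $B$. Some element of $A\cup B$ is at distance at least $2^{-\iota}\Delta$ from its centre. Given that $a$ (or $b$) is this element, with probability at least $1-3\eta$ we have $D(x)\le2\iota$ and $D(y)>0.9u$, and hence $|t|>e^{u/2}$. Without conditioning, $|t|>e^{u/2}$ requires $D(x)\le0.9u$ or $D(y)>u$, and so has probability at most $2\eta$. Then \eqref{H} gives $c_0-3\eta\ll K\eta=c_1$, which is false for small $c_1$. This proves \eqref{spread}.

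Put $X=\min\{D(x),u\}$. By the definition of $u$ we have $\PP(X=u)\ge\eta$, so $\Var X\gg\eta^2u^2$. The independence of $a$ and $b$ gives $\Var X\le\EE\Var(X\mid a)+\EE\Var(X\mid b)$. By symmetry, we may assume that $\EE\Var(X\mid b)\gg\eta^2u^2$.

Let $g(r)$ be the point of $[-u,u]$ nearest to $r$, and define
$$f(r)=\int_0^u\phi(r-s)\,ds,\qquad \bar g(r)=\EE\, g(r-D(y)).$$
Both functions are nondecreasing. Both have slope at least $1/4$ on $[0,u]$; for $\bar g$ this is because $D(y)\in[0,u]$ with probability at least $1/2$. Writing a covariance in terms of two independent samples, we find that
$$\eta^2u^2\ll\EE\Cov\big(f(D(x)),\bar g(D(x))\mid b\big).$$
Now $D(x)-D(y)=-\log|t|$, so the right side equals
$$\int_0^u\EE\Big[\big\langle\EE(\xi_s(a)\mid b,t)-\EE\xi_s(a),\ \xi_s(b)\big\rangle\, g(-\log|t|)\Big]\,ds.$$
By \eqref{gamma} and the Cauchy--Schwarz inequality, this is at most $u^{3/2}(\int_0^u\Gamma)^{1/2}$. Hence $\int_0^u\Gamma\gg\eta^4u$.
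\end{proof}

We can now finish the argument.

\begin{proof}[Proof of Theorem \ref{energy}]
Let $Y_v-\iota_v\log(1/\tau)$ be the least $s\ge u_v$ with $Q(v,s)\le\tau$. By Lemma \ref{TU} and the choice of $Y_v$,
\begin{equation}\label{Y}
\sum_vY_v\le U+T/\tau+\log(1/\tau)\ll U/\tau,\qquad \EE\big[1_G(a,b)\,k_{v,Y_v}(x)\big]\ll\tau.
\end{equation}
By Lemma \ref{gain},
\begin{equation}\label{lower}
\sum_v\int_{-\infty}^{Y_v}\Gamma_v(s)\,ds\gg\eta^4U.
\end{equation}
The left side is the sum of the expectations of
$$Z=\sum_v\int_{-\infty}^{Y_v}\big(k_{v,s}(a-a^*)-k_{v,s}(a-b)\big)\,ds$$
and of the same expression with $b-b^*$ in place of $a-a^*$. We bound $\EE Z$; the other term is treated identically. Since $k_{v,s}\le1$ and $D_v\ge0$, we always have $Z\ll\sum_v(Y_v+\iota_v)\ll U/\tau$.

Let $q^*$ be a conditionally independent copy of $q$ given $(b,t)$, with first entry $a^*$. Let $q'$ be a further quadruple which, given $t$, is independent of both. Then $(q,q')$ and $(q',q^*)$ are random moves; call their multipliers $\lambda_1$ and $\lambda_2$. If $q$ is diffuse and $\PP(b\mid t)\ge\sqrt\delta/N$, then $\PP(a\mid b,t)\le\sqrt\delta$. It follows that $\PP(a=a^*)\ll K\delta+\sqrt\delta$. By Lemma \ref{key}, outside an event of probability $O(K/L)$ both moves are tame and $a\ne a^*$. The exceptional event contributes at most $O(KU/(L\tau))$ to $\EE Z$.

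Suppose that we are outside this event. For nonzero differences $z$ and $z'$,
$$\int_{\mathbb R}\big(k_{v,s}(z')-k_{v,s}(z)\big)\,ds=D_v(z')-D_v(z).$$
Using \eqref{pf}, and then the monotonicity of $\phi_v$, we get
\begin{align*}
Z&=\sum_v\int_{Y_v}^\infty\big(k_{v,s}(x)-k_{v,s}(a-a^*)\big)\,ds\\
&\le\sum_vk_{v,Y_v}(x)\big(D_v(x)-D_v(a-a^*)\big)^+\\
&\le\sum_vk_{v,Y_v}(x)\big(\log^+|x^*/x|_v+\iota_v\big),
\end{align*}
where the last line uses $a-a^*=x-x^*$. If $D_v(y)\le S_v$, we apply \eqref{gcd} to $(q,q^*)$. Otherwise we use $x^*/x=\lambda_1\lambda_2$. In both cases
$$\log^+|x^*/x|_v\le2\min\{D_v(y),S_v\}+2\iota_v+\sum_{i=1}^2(\log|\lambda_i|_v-S_v-\iota_v)^+.$$
Together with \eqref{tame}, this gives
$$Z\ll\sum_vk_{v,Y_v}(x)\big(\min\{D_v(y),S_v\}+\iota_v\big)+p_0\sum_{i=1}^2(h(\lambda_i)+1).$$
Here $(a,b)$ and $(c,d)$ both lie in $G$. By their independence and \eqref{Y}, the first sum contributes $O(\tau(T+1))$ to the expectation. By Lemma \ref{TU} we conclude that
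$$\EE Z\ll\Big(\frac{K}{L\tau}+\tau+p_0\Big)U\ll KM^{-1/1000}\,U.$$
Comparison with \eqref{lower} yields $M^{1/1000}\ll K^5$. This is the desired contradiction.
\end{proof}

\section{Structural sum-product estimates}

\subsection{Proof of Theorem \ref{main}}

Theorem \ref{main} consists of the cases $B=-A$ and $B=A$ of the following statement.

\begin{theorem}\label{two}
There is an absolute constant $C$ such that, if $K\ge2$ and $A,B\subset\mathbb C$ satisfy $|A|=|B|=N$ and $\left|\frac{A-B}{A-B}\right|\le KN^2$, then $|A-B|\le K^CN$.
\end{theorem}

Large additive energy normally gives information only about subsets. The next lemma shows that, when there are few ratios, it controls the whole of $A-B$.

\begin{lemma}\label{boot}
Under the hypotheses of Theorem \ref{two}, if $E^+(A,B)=N^3/M$ then $|A-B|\le(KM)^{O(1)}N$.
\end{lemma}

\begin{proof}
Write $W=KM\ge2$. By the Balog--Szemer\'edi--Gowers Theorem \cite[Theorem 2.31]{TV}, there are $A'\subset A$ and $B'\subset B$, each of size at least $W^{-O(1)}N$, with $|A'-B'|\le W^{O(1)}N$. By the Pl\"unnecke--Ruzsa inequalities, every sum of boundedly many of the sets $\pm A'$ and $\pm B'$ has size at most $W^{O(1)}N$. We may assume that $|A'|,|B'|\ge2$, since otherwise $N\le W^{O(1)}$.

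Let $S\subset B$ be maximal such that the sets $A'-s$ with $s\in S$ are disjoint, and put $J=|S|$. Then $B\subset S+A'-A'$. To bound $J$, consider
$$P=B'\times A',\qquad P'=A'\times(A'+A'-S),$$
so that $|P|\le N^2$ and $|P'|\le W^{O(1)}JN^2$. For $a,c,e\in A'$, $d\in B'$ and $s\in S$, with $a\ne s$ and $c\ne d$, the line through $(d,e)\in P$ and $(c,e+a-s)\in P'$ has slope $(a-s)/(c-d)$. Thus at least $W^{-O(1)}JN^4$ pairs in $P\times P'$ span a line with nonzero slope in $\frac{A-B}{A-B}$.

Let $j\ge2$. The lines with at most $j$ points of $P'$ account for at most $j|P|KN^2$ of these pairs. By Theorem \ref{st}, the lines with more than $j$ points of $P'$ and exactly one point of $P$ account for $O(|P'|^2/j^2)$. By the same theorem and the Cauchy--Schwarz inequality, the remaining lines account for $O(|P||P'|/\sqrt j)$. Taking $j=2J^{2/3}$ gives $J\le W^{O(1)}J^{2/3}$, and so $J\le W^{O(1)}$.

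Exchanging the roles of $A$ and $B$, we also have $A\subset S'+B'-B'$ with $|S'|\le W^{O(1)}$. Hence $A-B$ is covered by $W^{O(1)}$ translates of $B'-B'+A'-A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Define $M\ge1$ by $E^+(A,B)=N^3/M$. By Lemma \ref{boot}, it suffices to show that $M\le K^{O(1)}$. If $M\ge K$, the same lemma gives $|A-B|\le M^\Lambda N$ with an absolute constant $\Lambda$. Theorem \ref{energy} then shows that $M\le K^{C(\Lambda)}$.
\end{proof}

\subsection{A set with few products of sums and a large sum set}

For a large integer $n$, let $\epsilon n^2$ be the number of distinct products of two integers from $\{1,\dots,4n\}$. Erd\H{o}s \cite{E} showed that $\epsilon\to0$ as $n\to\infty$. Let $A\subset\{1,\dots,n\}$ consist of the integers up to $\sqrt\epsilon\,n+\sqrt n$, together with the multiples of $\lfloor\sqrt n\rfloor$. Then
$$\epsilon n^2\ll|A|^2,\qquad |A|=o(n),\qquad |A\pm A|\gg n.$$
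Each of the sets $(A+A)(A+A)$, $(A-A)(A-A)$ and $A(A+A+A+A)$ has $O(\epsilon n^2)=O(|A|^2)$ elements, while $|A\pm A|/|A|\to\infty$. So among the four statements proposed in \cite{RNZ}, the two about ratios are true and the two about products are false.

\end{document}
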